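\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\title[Dirac systems with bounded potentials]{Inverse problems with local data for Dirac systems with bounded potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
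We show that a bounded measurable Hermitian potential in a Dirac system is determined, up to gauge, by Cauchy data on an arbitrary open subset of the boundary. A nondegeneracy condition is imposed on the inaccessible boundary, and an example shows that it cannot be omitted. The result is new even for full data, where Lipschitz continuity was required. It follows from a theorem without boundary conditions: in dimensions $n\geq3$, a Dirac operator with a locally bounded matrix potential is determined by the restriction of any fundamental solution to any open set. The main tool is a Carleman estimate on a family of shrinking balls, in which the potentials are never differentiated.
\end{abstract}

\maketitle

\section{Introduction}

We study the recovery of the potential in a Dirac system from measurements on an arbitrarily small part of the boundary, assuming only that the potential is bounded and measurable. The model for such questions is Calder\'on's problem \cite{Cal} of finding the conductivity $\kappa$ from the Cauchy data of solutions of $\nabla\cdot(\kappa\nabla u)=0$. With data on the whole boundary and $n\geq3$, uniqueness holds for smooth conductivities \cite{SU} and for Lipschitz ones \cite{CR}. It also holds for Schr\"odinger operators with bounded magnetic potentials \cite{KU}.

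For partial data, the methods based on Carleman weights \cite{BU,KSU} and on reflection \cite{Is} restrict the geometry of the measurement set. See \cite{KS} for a survey, and \cite{UW} for a recent result on recovery near the boundary. Two preprints of OpenAI \cite{OA1,OA2} remove these restrictions for smooth metrics and for smooth unitary connections of rank two.

Partial data results for the Maxwell system and the Hodge Laplacian are given in \cite{COS,COST,CST}. For the Dirac system, uniqueness with full data is due to Nakamura and Tsuchida \cite{NT} for smooth magnetic and electric potentials, and to Salo and Tzou \cite{ST1} for Lipschitz ones. In \cite{ST2}, which is our starting point, Salo and Tzou treat smooth potentials with observations near the front face of the boundary. A geometric Calder\'on problem for spinors is studied in \cite{Va}. The methods of \cite{NT,ST1,ST2} pass to a second order system whose coefficients contain derivatives of the potential. When the potential is merely bounded these are distributions, and the corresponding constructions of complex geometrical optics solutions are no longer available.

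We now describe the problem. Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices, let $D=-i\nabla$, and put
\[
\gamma_j=\begin{pmatrix}0&\sigma_j\\ \sigma_j&0\end{pmatrix},\qquad P(D)=\gamma\cdot D,\qquad \cL_V=P(D)+V.
\]
Here $V$ is a bounded measurable Hermitian $4\times4$ matrix function in a bounded connected Lipschitz domain $\Omega\subset\R^3$. The main example is
\begin{equation}\label{em}
V=\begin{pmatrix}q_+I_2&\sigma\cdot A\\ \sigma\cdot A&q_-I_2\end{pmatrix},
\end{equation}
with a real magnetic potential $A$ and real electric potentials $q_\pm$. We consider solutions $u=(u_+,u_-)\in H^1(\Omega)^2\times L^2(\Omega)^2$ of $\cL_Vu=0$. For these $\sigma\cdot Du_-\in L^2$, so $(\sigma\cdot\nu)u_-$ has a trace in $H^{-1/2}(\partial\Omega)^2$. For an open set $\Gamma\subset\partial\Omega$ the local Cauchy data set is
\[
C_V^\Gamma=\big\{(u_+|_{\partial\Omega},(\sigma\cdot\nu)u_-|_\Gamma)\,;\ \cL_Vu=0\text{ in }\Omega,\ \supp(u_+|_{\partial\Omega})\subset\Gamma\big\}.
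\]
Thus both the inputs and the observations are confined to $\Gamma$. If $V_{--}$ is the lower right $2\times2$ block of $V$, we assume:
\begin{equation}\label{nondeg}
\begin{gathered}
\text{each point of }\partial\Omega\smallsetminus\Gamma\text{ has a neighborhood in which}\\
V_{--}\geq c\text{ a.e. or }V_{--}\leq-c\text{ a.e., for some }c>0.
\end{gathered}
\end{equation}
For continuous potentials of the form \eqref{em} this is the condition of \cite{ST2} that $q_-\neq0$ on the inaccessible boundary. It is void when $\Gamma=\partial\Omega$.

Let $\cA$ be the algebra of matrices commuting with all products $\gamma_j\gamma_k$. For $g\in\cA$ put $g'=\gamma_1g\gamma_1$, so that $\gamma_jg=g'\gamma_j$ for all $j$. A \emph{gauge transformation} from $V_1$ to $V_2$ is a locally Lipschitz function $g$, whose values are invertible elements of $\cA$, such that $\cL_{V_2}g=g'\cL_{V_1}$. Equivalently,
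\begin{equation}\label{gauge}
\textstyle\sum_j\gamma_jD_jg+V_2g=g'V_1.
\end{equation}

\begin{thm}\label{thm:boundary}
Let $\Omega\subset\R^3$ be a bounded connected Lipschitz domain, and let $\Gamma\subset\partial\Omega$ be any nonempty open set. Let $V_1,V_2\in L^\infty(\Omega)$ be Hermitian and satisfy \eqref{nondeg}. If $C_{V_1}^\Gamma=C_{V_2}^\Gamma$, then there is a gauge transformation $g$ from $V_1$ to $V_2$ which is Lipschitz in $\overline\Omega$ and equal to $I$ on $\Gamma$.

If $V_1,V_2$ have the form \eqref{em}, then $g$ is a scalar of modulus one and $A_1-A_2=g^{-1}Dg$. In particular $\nabla\times A_1=\nabla\times A_2$, and $q_{1,\pm}=q_{2,\pm}$ in $\Omega$.
\end{thm}

To our knowledge this is new already for $\Gamma=\partial\Omega$ and potentials of the form \eqref{em}. Compared with \cite{ST2}, there is no condition on the size or position of $\Gamma$, no smoothness, no agreement of the potentials on the boundary, and no restriction on their matrix structure. Condition \eqref{nondeg} cannot be omitted, even for smooth potentials and with inputs on the whole boundary (Proposition \ref{prop:example}).

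Theorem \ref{thm:boundary} is a consequence of an interior statement. Let now $\gamma_1,\dots,\gamma_n$ be any Hermitian $N\times N$ matrices with $\gamma_j\gamma_k+\gamma_k\gamma_j=2\delta_{jk}I$, and define $\cL_V$ and gauge transformations as above. A \emph{fundamental solution} of $\cL_V$ in an open set $M\subset\R^n$ is a continuous linear map $G:L^2_{\rm comp}(M)\to L^2_{\rm loc}(M)$ with $\cL_VGF=F$, and with $G\cL_Vu=u$ for $u\in H^1_{\rm comp}(M)$. Its adjoint $G^*$ is a fundamental solution of $\cL_V^*=\cL_{V^*}$. We say that $G_1=G_2$ on $E\times E$ if $G_1F=G_2F$ in $E$ for all $F\in L^2_{\rm comp}(E)$.

\begin{thm}\label{thm:interior}
Let $M\subset\R^n$ be open and connected, $n\geq3$. Let $V_1,V_2\in L^\infty_{\rm loc}(M;\C^{N\times N})$, and let $G_j$ be a fundamental solution of $\cL_{V_j}$ in $M$. Suppose that $G_1=G_2$ on $E\times E$ for a nonempty open set $E\subset M$. Then there is a gauge transformation $g$ from $V_1$ to $V_2$ in $M$ such that $g=I$ in $E$ and $G_2=gG_1(g')^{-1}$.
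\end{thm}

The potentials need not be Hermitian here, and nothing is assumed near $\partial M$. For example, $G_j$ may be the resolvent at one energy of any self-adjoint realization. Taking for $M$ the complement of a finite set allows Coulomb singularities at unknown points. We do not treat general potentials in the scale invariant class $L^n$.

The plan of the proof of Theorem \ref{thm:interior} is taken from \cite{OA1}. One continues a kernel which solves one equation in each variable, and uses its flux to transfer solutions of the first equation to solutions of the second. One then shows that this transfer is local by an estimate on shrinking spheres. The coefficients in \cite{OA1} are smooth, and we use no result from that paper. The new ingredient is an estimate on weighted Bergman spaces of balls (Proposition \ref{prop:key}) which tolerates a bounded matrix potential in each variable. It yields both the continuation to smaller balls and a bound which is uniform as the radii tend to zero.

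Section \ref{sec:reduction} deduces Theorem \ref{thm:boundary} from Theorem \ref{thm:interior}. Section \ref{sec:solutions} constructs a transfer operator which is local up to a small distance. In Section \ref{sec:uniqueness} we show that it is multiplication by a matrix, and prove Theorem \ref{thm:interior}. The estimate needed for this is proved in Section \ref{sec:carleman}.

Several other ideas have earlier sources. Logarithmic Carleman weights for Dirac operators appear in \cite{Je}, and quantitative Runge approximation by duality in \cite{RS}. The continuation in Section \ref{sec:solutions} is in the spirit of cross theorems for separately harmonic functions \cite{Ze}. The comparison of raising and lowering operators goes back to \cite{GK}; see also \cite{PSU}. Our treatment of the varying Bergman projection is modeled on \cite{Be}.

\section{Reduction to fundamental solutions}\label{sec:reduction}

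We write $(u|v)$ and $\norm{u}$ for $L^2$ inner products and norms, $\norm{u}_B=\norm{u}_{L^2(B)}$, and $\cL_j=\cL_{V_j}$. By elliptic regularity, an $L^2_{\rm loc}$ solution of $\cL_Vu=0$ with $V$ locally bounded lies in $W^{1,q}_{\rm loc}$ for all $q<\infty$. If it vanishes in an open subset of a connected set, it vanishes identically (see Lemma \ref{lemma:expansion}).

\begin{lemma}\label{lemma:gauge}
Let $n\geq3$. An $\cA$-valued solution $g\in W^{1,1}_{\rm loc}$ of \eqref{gauge} satisfies $\abs{\nabla g}\leq C(\abs{V_1}+\abs{V_2})\abs{g}$.
\end{lemma}
\begin{proof}
Conjugation $C_{jk}$ by $\gamma_j\gamma_k$, $j\neq k$, fixes $\cA$. It changes the signs of $\gamma_j,\gamma_k$ and fixes the other $\gamma_i$. If $j,k,l$ are distinct, then
$(1-C_{jk})(1-C_{jl})\sum_i\gamma_iD_ig=4\gamma_jD_jg$.
\end{proof}

Assume the hypotheses of Theorem \ref{thm:boundary}. The boundary points at which the condition in \eqref{nondeg} fails for $V_1$ or $V_2$ form a compact subset of $\Gamma$. Cover them by a nonempty finite union $\mathcal O$ of open balls centered on $\Gamma$, with $\overline{\mathcal O}\cap\partial\Omega\subset\Gamma$. Put
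\[
M=\Omega\cup\mathcal O,\qquad E=\mathcal O\smallsetminus\overline\Omega,\qquad X=H^1_0(M)^2\times L^2(M)^2,
\]
and extend both potentials by $V_j=iI$ in $E$.

\begin{lemma}\label{lemma:cap}
The operators $\cL_j:X\to X^*$ are invertible. Their inverses $G_j$ are fundamental solutions in $M$, and $G_1=G_2$ on $E\times E$.
\end{lemma}
\begin{proof}
Modulo compact operators, $\cL_j$ commutes with smooth cutoffs and is given by
\[
u\mapsto(f_+,f_-)=(\sigma\cdot Du_-,\ \sigma\cdot Du_++V_{--}u_-).
\]
Always $\norm{\nabla u_+}=\norm{\sigma\cdot Du_+}\leq\norm{f_-}+C\norm{u_-}$. Near each point of $\partial M$ we have $\re((\pm1-i)V_{--})\geq c$ for one of the two signs. For $u$ supported there,
\[
\norm{u_-}^2\leq C\abs{(V_{--}u_-|u_-)}\leq C\norm{f_-}\norm{u_-}+C\norm{u_+}_{H^1}\norm{f_+}_{H^{-1}}.
\]
For $u$ supported in an interior ball, ellipticity gives $\norm{u_-}\leq C\norm{f_+}_{H^{-1}}+C\norm{u_-}_{H^{-1}}$. By a partition of unity, $\cL_j$ has closed range. Since $\operatorname{Im}(\cL_ju|u)=\norm{u}_E^2$, unique continuation shows that $\cL_j$ is injective. So is its adjoint, and hence $\cL_j$ is invertible.

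Let $F\in L^2_{\rm comp}(E)$ and $u=G_1F$. The trace of $u_+$ on $\partial\Omega$ is supported in $\overline{\mathcal O}$. Hence there is a solution $\tilde u$ of $\cL_2\tilde u=0$ in $\Omega$ with the same Cauchy data as $u$. The function equal to $\tilde u$ in $\Omega$ and to $u$ in $E$ belongs to $X$. It solves the second equation with source $F$, because the traces match on $M\cap\partial\Omega\subset\Gamma$. It is therefore $G_2F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:boundary}]
Theorem \ref{thm:interior} gives a gauge transformation $g$ in $M$ with $g=I$ on $\mathcal O\cap\partial\Omega$. By Lemma \ref{lemma:gauge} and Gronwall's inequality, $g$ is Lipschitz in $\overline\Omega$ and is determined by its value at one point. Enlarging $\mathcal O$ to contain any given point of $\Gamma$ shows that $g=I$ on $\Gamma$.

The algebra $\cA$ consists of the matrices $g_0\otimes I_2$ with $g_0\in\C^{2\times2}$. For potentials \eqref{em}, the coefficient of $\sigma_j$ in \eqref{gauge} gives $D_jg_0=(A_1-A_2)_jg_0$. Since $g_0=I$ on $\Gamma$ and the $A_j$ are real, $g$ is a scalar of modulus one. The rest of \eqref{gauge} says that $q_{1,\pm}=q_{2,\pm}$.
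\end{proof}

\begin{prop}\label{prop:example}
Let $\Omega$ be the unit ball, $1/2\leq a<1$, and $\Gamma=\partial\Omega\cap\{x_3<a\}$. Let $V_1=0$, and let $V_2$ be given by \eqref{em} with $A=0$, $q_-=0$ and $q_+=q(x_3)$, where $q$ is smooth and vanishes for $x_3\leq a$. Then the sets of all pairs $(u_+|_{\partial\Omega},(\sigma\cdot\nu)u_-|_\Gamma)$ are the same for $V_1$ and $V_2$.
\end{prop}
\begin{proof}
If $\sigma\cdot Du_+=0$, then $\sigma\cdot D$ also annihilates $\sigma_3u_+(x',2t-x_3)$. Put $w=0$ for $x_3\leq a$, and otherwise
\[
w(x)=-i\int_a^{x_3}q(t)\,\sigma_3u_+(x',2t-x_3)\,dt.
\]
This is well defined since $0<2t-x_3\leq x_3$. We have $w\in H^1(\Omega)^2$ and $\sigma\cdot Dw=-qu_+$. So $(u_+,u_-)\mapsto(u_+,u_-+w)$ is a bijection between the two solution spaces which preserves the data.
\end{proof}

\section{Construction of solutions}\label{sec:solutions}

Write $\cD=\gamma\cdot\nabla=iP(D)$. Solutions of $\cD m=0$ are called monogenic. Let $\cM_k$ be the space of $\C^N$-valued homogeneous monogenic polynomials of degree $k$. We use the following standard facts \cite{DSS}. For $m\in\cM_k$ one has $\cD((\gamma\cdot x)m)=(2k+n)m$. Every polynomial is a sum of terms $(\gamma\cdot x)^jm$ with $m$ monogenic. The spaces $\cM_k$ and $(\gamma\cdot x)\cM_k$, $k\geq0$, consist of harmonic polynomials and give an orthogonal decomposition of $L^2(S^{n-1})^N$. In the variable $t=\log\abs x$,
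\begin{equation}\label{polar}
(\gamma\cdot x)\cD=\partial_t-S,
\end{equation}
where $S$ acts on these spaces as $k$ and $1-n-k$ respectively.

\begin{lemma}\label{lemma:expansion}
Let $B_t$ denote concentric balls, and suppose $R\norm{V}_{L^\infty(B_R)}\leq1/4$.

(a) If $t_1<t_2<t_3\leq R$ and $0<\theta<\log(t_3/t_2)/\log(t_3/t_1)$, then solutions of $\cL_Vu=0$ in $B_{t_3}$ satisfy
$\norm{u}_{B_{t_2}}\leq C\norm{u}_{B_{t_1}}^\theta\norm{u}_{B_{t_3}}^{1-\theta}$.

(b) Every solution $u$ in $B_t$, $t\leq R$, is the locally uniform sum of a series $\sum_{k\geq0}u_k$ of solutions in $B_R$. The terms depend only on the germ of $u$ at the center. For $t_0<t$ and $t'\leq R$,
\[
\norm{u_k}_{B_{t'}}\leq C(t'/t_0)^k\norm{u}_{B_t},
\]
with $C$ independent of $k$ and $u$.
\end{lemma}
\begin{proof}
Take the center at $0$ and extend $V$ by zero. For $\tau\in\frac12+\mathbf Z$, \eqref{polar} and a Neumann series show that $\cL_V$ has a two-sided inverse $R_\tau$ in $\R^n\smallsetminus\{0\}$ with
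\[
\norm{\abs x^{-\tau-n/2}R_\tau F}\leq4\norm{\abs x^{1-\tau-n/2}F}.
\]
Applying this to $u$ times an annular cutoff and optimizing in $\tau$ gives (a).

For (b), take $\chi\in C_c^\infty(B_t)$ equal to $1$ on $B_{t_0}$, and put $v_k=R_{k+1/2}\cL_V(\chi u)$. Then $\norm{v_k}_{B_{t'}}\leq C(t'/t_0)^k\norm{u}_{B_t}$. The functions $u_0=\chi u-v_0$ and $u_k=v_{k-1}-v_k$ are solutions, also across the origin since $\abs x^{-1}v_k\in L^2_{\rm loc}$. Their sum is $u$ in $B_{t_0}$. They do not depend on $\chi$, because $R_\tau\cL_Vw=w$ when $w$ is compactly supported away from $0$.
\end{proof}

For the rest of this section we assume:
\begin{equation}\label{local}
\begin{gathered}
W\text{ is an open ball with }\overline W\subset M,\quad p\in\partial W,\\
G_1=G_2\text{ on }W\times W.
\end{gathered}
\end{equation}
Then $V_1=V_2$ in $W$, as one sees by applying $\cL_2$ to $G_2\cL_1u=u$ in $W$, for $u\in C_c^\infty(W)$. Let $B$ be a ball meeting $W$, and let $\cL_1u=0$ in $B$. A \emph{transfer} of $u$ to $B$ is a solution of $\cL_2\tilde u=0$ in $B$ with $\tilde u=u$ in $B\cap W$. It is unique if it exists.

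\begin{lemma}\label{lemma:crude}
For small $R>0$ there is $R'>0$ such that every solution of $\cL_1u=0$ in $L^2(B(p,3R))$ has a transfer $\tilde u$ to $B(p,R')$, with $\norm{\tilde u}_{B(p,R')}\leq C\norm{u}_{B(p,3R)}$.
\end{lemma}
\begin{proof}
Assume $\norm{u}_{B(p,3R)}=1$. Fix a ball $W'$ compactly contained in $W\cap\{3R<\abs{x-p}<4R\}$. For $f\in L^2(B(p,R))$ let $v=G_1^*f$. Take $\chi\in C_c^\infty(B(p,3R))$ equal to $1$ on $B(p,2R)$. Then $(u|f)=((P(D)\chi)u|v)$. A chain of three-ball inequalities in the annulus $R<\abs{x-p}<4R$ gives, for some $\theta\in(0,1)$, some $C_1$ and all $k\geq0$,
\[
\abs{(u|f)}\leq C\norm{v}_{W'}^\theta\norm f^{1-\theta}\leq C(e^{C_1k}\norm{v}_{W'}+e^{-k}\norm f).
\]
By the Hahn--Banach theorem there are $F_k\in L^2(W')$ with
\[
\norm{F_k}\leq Ce^{C_1k},\qquad \norm{u-G_1F_k}_{B(p,R)}\leq Ce^{-k}.
\]
The solutions $G_2(F_{k+1}-F_k)$ are $O(e^{C_1k})$ in $L^2(B(p,R))$ and $O(e^{-k})$ in $L^2(W\cap B(p,R))$. Apply Lemma \ref{lemma:expansion}(a) with $t_1=R/4$ and $t_3=R/2$, the inner ball being contained in $W$ and tangent to $\partial W$ at $p$. If $t_2$ is close to $t_1$, then $\theta$ may be taken close to $1$, and these solutions decay exponentially in the middle ball. That ball contains $p$, and $\lim G_2F_k$ is the required transfer.
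\end{proof}

Choose coordinates so that $p=0$ and $e_n$ is the outer normal of $W$ at $p$. Passing to the variable $x/\rho$, with $\rho$ small, will be called \emph{rescaling}. It multiplies the potentials by $\rho$, and $W$ tends to the half-space $\{x_n<0\}$ as $\rho\to0$.

\begin{prop}\label{prop:transfer}
Let $\eta>0$. After rescaling with any sufficiently small $\rho$, there is a linear map $T$ from solutions of $\cL_1u=0$ in $B(0,1/2)$ to solutions of the second equation in $B(0,1/4)$, such that $Tu=u$ in $W\cap B(0,1/4)$ and
\[
\abs{Tu(y)}\leq C\norm{u}_{B(y,\eta)},\qquad y\in B(0,1/4).
\]
\end{prop}
\begin{proof}
Let $\eta'>0$ be small. Fix $n$ affinely independent points $b$ on the hyperplane $x_n=-1$, with $\abs b\leq2$. For small $\rho$ we have $B(0,10)\cap\{x_n<-1/2\}\subset W$.

\emph{Step 1.} We claim that, for small $\rho$, solutions in $B(b,t)$ have bounded transfers to $B(b,t')$ whenever $t'\leq\min(t-\eta',3)$. This is trivial if $t'\leq1/4$. Otherwise we may take $t=t'+\eta'$ and put $t_0=t'+\eta'/2$. Expand $u=\sum u_k$ about $b$, with $u_k$ solutions in $B(b,4R/\rho)$, and transfer $u_k$ by Lemma \ref{lemma:crude}. Then
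\[
\norm{\tilde u_k}_{B(b,1/4)}\leq C(4t_0)^{-k}\norm u_{B(b,t)},\quad
\norm{\tilde u_k}_{B(b,R'/2\rho)}\leq C(4R/\rho t_0)^k\norm u_{B(b,t)}.
\]
Lemma \ref{lemma:expansion}(a) gives $\norm{\tilde u_k}_{B(b,t')}\leq C\lambda^k\norm u_{B(b,t)}$ for any
\[
\lambda>\frac1{4t_0}(4t')^{\log(16R/\rho)/\log(2R'/\rho)}.
\]
The right side tends to $t'/t_0$ as $\rho\to0$, uniformly in $t'$. Thus $\sum\tilde u_k$ converges, and the claim follows.

\emph{Step 2.} Transferring $G_1F$, for $F$ supported outside $\overline B(b,t)$, defines a matrix kernel $K_b^+(y,x)$ on the set
\[
\abs{y-b}<3,\qquad\abs x<10,\qquad\abs{y-b}+\eta'<\abs{x-b}.
\]
It satisfies
\begin{equation}\label{kernel}
\begin{gathered}
\cL_2K(\,\cdot\,,x)=0,\qquad\cL_1^*K(y,\cdot\,)^*=0,\\
K=G_1\text{ for }y\in W,\qquad K=G_2\text{ for }x\in W.
\end{gathered}
\end{equation}
The second equation holds because $G_1\cL_1w=w$ vanishes in the ball when $w$ is compactly supported outside it. The last identity holds because $G_2F$ is the transfer of $G_1F$ when $F$ is supported in $W$. By elliptic regularity the kernel is continuous. The same construction for the pair $(G_2^*,G_1^*)$ gives a kernel $K_b^-$ satisfying \eqref{kernel} on the set with $x$ and $y$ interchanged.

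These kernels agree at all points $(y,x)\in B(0,1/2)^2$ where two of them are defined. For $K_b^+$ and $K_{b'}^+$, fix $y$. Both are defined for $x$ in $B(0,10)$ outside the union of two intersecting balls. This set is connected and meets $W$, so \eqref{kernel} and unique continuation apply. The case of $K_b^-$ and $K_{b'}^-$ is symmetric. For $K_b^+$ and $K_{b'}^-$, we have $b\neq b'$, and for fixed $y$ both are defined on
\[
B(b',\abs{y-b'}-\eta')\smallsetminus\overline B(b,\abs{y-b}+\eta').
\]
This set is connected. If it is nonempty it meets $W$, since the point of the closed first ball farthest from $b$ lies on $x_n=-1$.

\emph{Step 3.} On $B(0,1/2)$ we have $\abs{x-y}\leq C_2\max_b\big|\abs{x-b}-\abs{y-b}\big|$. We have therefore obtained a kernel $K$ satisfying \eqref{kernel} for $x,y\in B(0,1/2)$ with $\abs{x-y}>C_2\eta'$. Take $3C_2\eta'<\min(\eta,1/4)$ and define
\[
Tu(y)=\int K(y,x)\,\cL_1(\chi u)(x)\,dx,
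\]
where $\chi\in C_c^\infty(B(y,3C_2\eta'))$ equals $1$ on $B(y,2C_2\eta')$. By \eqref{kernel} this is independent of $\chi$, which may thus be kept fixed as $y$ varies locally. Hence $\cL_2Tu=0$. For $y\in W$ we get $Tu=G_1\cL_1(\chi u)=u$. The bound holds since $\cL_1(\chi u)=(P(D)\chi)u$.
\end{proof}

\section{Uniqueness proof}\label{sec:uniqueness}

We continue to assume \eqref{local}, and show that $T$ is multiplication by a matrix near $p$. It is convenient to make the unknown region convex. The Kelvin transform $\hat u(x)=\abs x^{-n}(\gamma\cdot x)u(x/\abs x^2)$ satisfies $\cD\hat u=-\abs x^{-2}\widehat{\cD u}$. We apply it with center $-e_n$, noting that the rescaled ball $W$ contains $B(-e_n,1)$. Put
\[
B_*=B(e_n/3,2/3),\qquad O=B(0,1/8),\qquad Z=\overline B(-e_n,1).
\]
Here $B_*$ is the image of $B(0,1/2)$. Let $\cS$ be the space of solutions of the transformed equation $\cL_1u=0$ in $L^2(B_*)$. For any prescribed $\eps_0,\eta>0$, Proposition \ref{prop:transfer} gives a linear map $T$ from $\cS$ to solutions of the transformed second equation in $O$, with
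\begin{equation}\label{normal}
\begin{gathered}
\norm{V_j}_{L^\infty(B_*)}\leq\eps_0,\qquad Tu=u\text{ in }O\smallsetminus Z,\\
\abs{Tu(y)}\leq C\norm u_{B(y,\eta)}\quad(y\in O).
\end{gathered}
\end{equation}
We take $\eps_0\leq1/8$ and extend $V_1$ by zero. Then Lemma \ref{lemma:expansion}(b), with $R=2$, expands solutions near any point of $O$ in elements of $\cS$.

For $y_0\in O$, let $\delta(y_0)$ be the infimum of those $t$ for which
\[
\norm{Tu}_{O'}\leq C\norm u_{B(y_0,t)},\qquad u\in\cS,
\]
with some $C$ and some neighborhood $O'$ of $y_0$. Thus $\delta\leq\eta$, and $\delta=0$ outside $Z$. If $t>\delta(y_0)$, approximation by elements of $\cS$ defines $Tu$ near $y_0$ for every solution $u$ in $B(y_0,t)$. This extension is continuous for locally uniform convergence in $B(y_0,t)$.

We will compare $\delta$ with a family of radii. Put
\[
\omega(y)=\abs y^2+4y_n,\qquad d=1/512.
\]
Then $\omega\geq-1/2$ in $O$ and $\omega\leq-\abs y^2$ in $Z$. Given $C_0\geq10$ and $\ell\geq\ell_0=2+6\log C_0$, define $\psi$, $r=r_\ell$ and $\Lambda$ on $\overline O$ by
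\begin{equation}\label{profile}
\omega+d=\frac\psi\ell-C_0e^{-\psi/3},\qquad r=e^{-\psi},\qquad
\frac1\Lambda=\frac1\ell+\frac{C_0}3r^{1/3}.
\end{equation}
Thus $\psi$ is a function of $\omega$, with derivative $\Lambda$. We have $C_0r^{1/3}<1$, since otherwise $\psi\leq3\log C_0$ and \eqref{profile} gives $\omega+d<-1/2$. Differentiating \eqref{profile} shows that $0\leq d\Lambda/d\omega\leq\Lambda^2$ and $\abs{d^2\Lambda/d\omega^2}\leq\Lambda^3$. Consequently
\begin{equation}\label{profilebounds}
\begin{gathered}
\Lambda\geq1,\qquad r\Lambda^3\leq27C_0^{-3},\qquad\abs{\nabla r}\leq1,\qquad\nabla^2\psi\geq I,\\
\abs{\nabla\Lambda}\leq C\Lambda^2,\qquad\abs{\nabla^j\psi}\leq C\Lambda^j\quad(j=1,2,3),
\end{gathered}
\end{equation}
with $C$ depending only on $n$. Also, by \eqref{profile},
\begin{equation}\label{profileends}
r\geq(d/C_0)^3\ \text{ in }(Z\cap O)\smallsetminus B(0,1/16),\qquad r\leq e^{-\ell(\omega+d)}\ \text{ in }O.
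\end{equation}

For $s\geq2$ and $z=(y,r)$, let $L^2_z$ be the space with norm
\[
\norm u_z^2=\int\abs u^2\varrho_z\,dx,\qquad
\varrho_z(x)=c_sr^{-n}\big(1-\abs{x-y}^2/r^2\big)_+^s.
\]
The constant $c_s$ makes the total mass equal to one, and $C^{-1}\leq c_s\leq Cs^{n/2}$. Let $\cS_z$ be the space of solutions of $\cL_1u=0$ in $B(y,r)$ which lie in $L^2_z$. Write $z(y)=(y,r(y))$. If $\delta(y)<r(y)$, put
\[
\cN(y)=\sup\{\abs{Tu(y)}\,;\ u\in\cS_{z(y)},\ \norm u_{z(y)}\leq1\}.
\]
The following estimate is proved in Section \ref{sec:carleman}.

\begin{prop}\label{prop:key}
There are $C_0$, $\eps_0$ and $C$, depending only on $n$ and $N$, with the following property. If $\ell\geq\ell_0$, $s\geq2$, and $\delta\leq r_\ell/2$ in $O$, then $\cN$ is locally bounded and
\[
\int\chi^2\cN^2\,dy\leq C\int\abs{\nabla\chi}^2\cN^2\,dy
\]
for all real $\chi\in C_c^\infty(B(0,1/10))$.
\end{prop}

Fix these $C_0$ and $\eps_0$. Choose $\eta$ so that $100\eta\leq(d/C_0)^3$ and $2\eta\leq r_{\ell_0}$ in $O$.

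\begin{lemma}\label{lemma:shrink}
For every $\ell\geq\ell_0$ one has $\delta\leq r_\ell/2$ in $O$, and
\begin{equation}\label{Nbound}
\int_{B(0,1/16)}\cN^2\,dy\leq Ce^{s/5000}
\end{equation}
with $C$ independent of $\ell$ and $s$.
\end{lemma}
\begin{proof}
Suppose that $\delta\leq r_\ell/2$ for some $\ell$. Fix $\chi$ as in Proposition \ref{prop:key}, equal to $1$ on $B(0,1/16)$. For $y\in\supp\nabla\chi$,
\[
\abs{Tu(y)}^2\leq Cr(y)^{-n}\norm u^2_{B(y,r(y)/100)}\leq C(1-10^{-4})^{-s}\norm u_{z(y)}^2.
\]
For $y\notin Z$ the first inequality is the interior estimate for $u$. For $y\in Z$ it follows from \eqref{normal} and \eqref{profileends}. Proposition \ref{prop:key} now gives \eqref{Nbound}.

We claim that $\delta\leq r_\ell/4$ in $O$. Outside $B(0,1/16)$ this follows from the choice of $\eta$. Let $y_0\in B(0,1/16)$ and $r_0=r(y_0)$, and let $B_t=B(y_0,t)$. For $y$ in a small neighborhood $O'$ of $y_0$,
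\[
\norm u_{z(y)}\leq Cs^{n/4}\big(\norm u_{B_{r_0/5}}+(35/36)^{s/2}\norm u_{B_{2r_0}}\big),
\]
where constants may now depend on $r_0$. Expand $u\in\cS$ about $y_0$. Lemma \ref{lemma:expansion}(b), with $t=r_0/4$ and $t_0=6r_0/25$, gives
\[
\norm{u_k}_{B_{r_0/5}}\leq C(5/6)^k\norm u_{B_{r_0/4}},\qquad
\norm{u_k}_{B_{2r_0}}\leq C9^k\norm u_{B_{r_0/4}}.
\]
Use \eqref{Nbound} with $s=200(k+1)$. Since $(35/36)^{100}<1/16$,
\[
\norm{Tu_k}_{O'}\leq C(k+1)^{n/4}e^{k/50}\big((5/6)^k+(9/16)^k\big)\norm u_{B_{r_0/4}}.
\]
This is summable. The series $\sum u_k$ converges to $u$ in $B_{r_0}$ and $\delta(y_0)<r_0$, so $Tu=\sum Tu_k$ near $y_0$. The claim follows.

The function $r_\ell$ is positive and jointly continuous in $(y,\ell)\in\overline O\times[\ell_0,\infty)$. Hence the set of $\ell$ with $\delta\leq r_\ell/2$ is closed, and by the claim it is open. It contains $\ell_0$.
\end{proof}

\begin{lemma}\label{lemma:localgauge}
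Assume \eqref{local}. In some ball $B$ centered at $p$ there is a gauge transformation from $V_1$ to $V_2$ which equals $I$ in an open subset of $B\cap W$.
\end{lemma}
\begin{proof}
Let $\mathcal E$ be convolution with the standard fundamental solution of $\cD$. If $\eps_0$ is small, $\Phi=(1+i\mathcal EV_1)^{-1}I$ is an invertible matrix function in $B_*$ whose columns lie in $\cS$. Put $g=(T\Phi)\Phi^{-1}\in W^{1,q}_{\rm loc}(O)$. For $u\in\cS$ and $y\in O$,
\[
\abs{Tu(y)-g(y)u(y)}\leq\cN(y)\,\norm{u-\Phi(\,\cdot\,)\Phi(y)^{-1}u(y)}_{z(y)}.
\]
Fix $s=2$ and let $\ell\to\infty$. Near $0$ we have $\omega>-d/2$, so $r_\ell\to0$ uniformly there by \eqref{profileends}. The last factor tends to zero uniformly by continuity, and $\cN$ stays bounded in $L^2$. Thus $Tu=gu$ near $0$.

Now undo the Kelvin transform and the rescaling. We obtain $g\in W^{1,q}(B)$, for all $q<\infty$, in a ball $B$ about $p$. It equals $I$ in an open subset of $B\cap W$ with $p$ in its closure, so it is invertible if $B$ is small. By Lemma \ref{lemma:expansion}(b), $gu$ solves the second equation whenever $u$ solves the first in an open subset of $B$. That is,
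\begin{equation}\label{product}
\textstyle\sum_j\gamma_jgD_ju+\big(\sum_j\gamma_jD_jg+V_2g\big)u=0.
\end{equation}

Fix $y\in B$, and vectors $\xi_j\in\C^N$ with $\sum\gamma_j\xi_j=0$. Let $m(x)=\sum(x_j-y_j)\xi_j$. In $B(y,t)$ consider the solution $u=(1+i\mathcal E1_{B(y,t)}V_1)^{-1}m$. Then $u=O(t)$. By the $L^2$ boundedness of $\nabla\mathcal E$, the quadratic mean of $\nabla u-\nabla m$ over $B(y,t)$ is also $O(t)$. Average \eqref{product} over this ball and let $t\to0$. Since $\nabla g\in L^q$ with $q>n$, we get $\sum\gamma_jg(y)\xi_j=0$.

Choose $\xi_1=\gamma_1e$ and $\xi_j=-\gamma_je$ for one $j\neq1$, with the other vectors zero. This gives $\gamma_1g\gamma_1=\gamma_jg\gamma_j$, so $g$ takes values in $\cA$. Inserting an invertible matrix solution in \eqref{product} now yields \eqref{gauge}. By Lemma \ref{lemma:gauge}, $g$ is locally Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:interior}]
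Fix a ball $E_0$ with $\overline{E_0}\subset E$. Call an open subset of $M$ \emph{matched} if it carries a gauge transformation $g$ from $V_1$ to $V_2$ with
\begin{equation}\label{matched}
G_2F=gG_1F,\qquad F\in L^2(E_0).
\end{equation}
The set $E$ is matched, with $g=I$.

The function $g$ is unique. Indeed, let $B$ be a small ball, and let $f\in L^2(B)$ be orthogonal to all $G_1F$ in \eqref{matched}. Then $G_1^*f$ vanishes in $E_0$, and hence in $M\smallsetminus\overline B$. So $f=\cL_1^*G_1^*f$ is orthogonal to every solution defined near $\overline B$. The functions $G_1F$ thus approximate the columns of an invertible matrix solution in $L^2(B)$, which proves uniqueness.

The union of all matched sets is therefore matched. Let $M_0$ be its component containing $E_0$. For $f\in L^2_{\rm comp}(M_0)$, the functions $G_2^*f$ and $((g')^*)^{-1}G_1^*(g^*f)$ both solve $\cL_2^*v=f$ in $M_0$. They agree in $E_0$ by \eqref{matched}, and hence in $M_0$. Thus
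\begin{equation}\label{conjugate}
G_2=gG_1(g')^{-1}\quad\text{on }M_0\times M_0.
\end{equation}

Suppose $M_0\neq M$. There is a ball $W\subset M_0$ with $\overline W\subset M$ and with a point $p\in\partial W\smallsetminus M_0$. By Lemma \ref{lemma:gauge}, applied also to $g^{-1}$, both $g$ and $g^{-1}$ are Lipschitz in $W$. So $g|_W$ extends to an invertible $\cA$-valued Lipschitz function $h$ near $\overline W$. There $(h')^{-1}\cL_2h$ is a Dirac operator with bounded potential and with fundamental solution $h^{-1}G_2h'$. By \eqref{conjugate}, the latter equals $G_1$ on $W\times W$.

Lemma \ref{lemma:localgauge} gives a gauge transformation $\tilde g$ for this pair in a ball $B$ about $p$, which we take disjoint from $E_0$. For $F\in L^2(E_0)$, the functions $h\tilde gG_1F$ and $G_2F$ solve the second equation in $B$ and agree in an open subset. Hence $B$ is matched, contradicting $p\notin M_0$.
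\end{proof}

\section{Carleman estimates}\label{sec:carleman}

It remains to prove Proposition \ref{prop:key}. We first express $u\mapsto Tu(y)$ as a functional on monogenic functions and derive a differential inequality for it. Then we prove a Carleman estimate for its Taylor coefficients. In this section $\lesssim$ denotes inequality up to a constant depending only on $n$ and $N$. In particular these constants do not depend on $s$, $\ell$ or $C_0$.

For $z=(y,r)$, let $\cM_z$ be the subspace of monogenic functions in $L^2_z$, and let $\Pi_z$ be the orthogonal projection onto it. This subspace is the orthogonal sum of the spaces $\cM_k$ translated to $y$.

\begin{lemma}\label{lemma:projection}
(a) $\cD$ has a right inverse $R_z$ on $L^2_z$, with $\Pi_zR_z=0$ and $\norm{R_z}\leq r/2$.

(b) Let $z'=(y',r-h)$ with $\abs{y-y'}\leq h/2$, where $h>0$ is small compared with $r/s$. If $v,\cD v\in L^2_z$, then
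\[
\norm{\Pi_{z'}v-\Pi_zv}_{z'}\lesssim h\norm{\cD v}_z.
\]
\end{lemma}
\begin{proof}
We may assume $z=(0,1)$. Write $\varrho=\varrho_z=e^{-2\phi}$. As a function of $t=\log\abs x$, $\phi$ satisfies $\phi''\geq2s\abs x^2$. For $w\in C_c^\infty(B(0,1))$ put $\tilde w=e^{\phi+(n-2)t/2}w$. By \eqref{polar} and an integration by parts in $t$,
\[
\int\frac{\abs{\cD w}^2}\varrho\,dx=\big\lVert(\partial_t-\phi'-S-\tfrac{n-2}2)\tilde w\big\rVert^2
\geq(\phi''\tilde w|\tilde w)\geq2s\int\frac{\abs w^2}\varrho\,dx.
\]
Part (a) follows by duality, taking the solution of least norm.

For (b), we first claim the following. If $m$ is a monogenic polynomial and $\dot\varrho$ is the derivative of $\varrho_z$ with respect to $y_j$ or $r$, then
\begin{equation}\label{divergence}
\dot\varrho\,m=\varrho\,m'+\cD(\varrho\,w),\qquad\norm w_z\lesssim\norm m_z,
\end{equation}
with $w$ a polynomial and $m'$ a monogenic polynomial. Put $\varrho_1=-2s\varrho/(1-\abs x^2)$. The derivatives in question are $-x_j\varrho_1$ and $-n\varrho-\abs x^2\varrho_1$. Modulo $\varrho$ times monogenic polynomials,
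\[
\varrho_1m\equiv\abs x^2\varrho_1m\equiv\cD(\varrho(\gamma\cdot x)m),\qquad
\varrho_1(\gamma\cdot x)m=\cD(\varrho m).
\]
This settles the derivative in $r$. For $m\in\cM_k$ we have $\cD^3(x_jm)=0$, so
\[
x_jm=m^++(\gamma\cdot x)m^0+\abs x^2m^-
\]
with $m^+,m^0,m^-$ monogenic of degrees $k+1,k,k-1$. The three terms are orthogonal on the unit sphere. We may take $-w=(\gamma\cdot x)m^++m^0+(\gamma\cdot x)m^-$. Each of these terms has degree at least $k$, and so has norm at most $\norm m_z$. For each of the three types, different $k$ give orthogonal contributions. This proves \eqref{divergence}, and by scaling it holds for every $z$.

By dilation and smoothing, it is enough to prove (b) for a polynomial $v$. Let $z_t$, $0\leq t\leq h$, be the segment from $z$ to $z'$. Then $v_t=\Pi_{z_t}v$ is a monogenic polynomial of degree at most $\deg v$, depending smoothly on $t$. Differentiate the orthogonality relations and use \eqref{divergence}. For every monogenic polynomial $m$,
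\[
\abs{(\dot v_t|m)_{z_t}}=\Big|\int(v-v_t)\cdot\bar m\,\dot\varrho_{z_t}\,dx\Big|\lesssim\norm{\cD v}_{z_t}\norm m_{z_t}.
\]
The function $r_t^2-\abs{x-y_t}^2$ decreases with $t$, so $\varrho_{z_t}\leq2\varrho_{z_{t'}}$ for $t\geq t'$. Integrating in $t$ gives (b).
\end{proof}

By (a), the map $\Pi_z:\cS_z\to\cM_z$ has the inverse $U_z=(1+iR_zV_1)^{-1}$, of norm at most $2$. Assume $\delta\leq r/2$, and define
\[
c(y):\cM_{z(y)}\to\C^N,\qquad c(y)m=(TU_{z(y)}m)(y).
\]
Its Hilbert--Schmidt norm $\norm{c(y)}$ is comparable to $\cN(y)$.

\begin{lemma}\label{lemma:equation}
The function $\cN$ is locally bounded. For a.e.\ $y\in O$ and all monogenic polynomials $m$, the function $c(\,\cdot\,)m\in H^1_{\rm loc}(O)$ satisfies
\[
\abs{\cD_y(c(y)m)}\lesssim\eps_0\norm{c(y)}\,\norm m_{z(y)}.
\]
\end{lemma}
\begin{proof}
Fix $y_0\in O$. For $(y,z)$ near $(y_0,z(y_0))$, let $\cN(y,z)$ be the norm of $u\mapsto Tu(y)$ on $\cS_z$. Since $\delta(y_0)\leq r(y_0)/2$, the map $T$ is bounded from solutions in $L^2(B(y_0,3r(y_0)/4))$ to solutions in a neighborhood of $y_0$. So $\cN(y,z)$ is bounded. It is upper semicontinuous: if $z_j\to z$ and $\norm{u_j}_{z_j}\leq1$, then a subsequence of $u_j$ converges locally uniformly to some $u\in\cS_z$ with $\norm u_z\leq1$.

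Let $y_1,y_2$ be near $y_0$. Put $z_i=z(y_i)$ and $z=(y_1,r(y_1)+4\abs{y_1-y_2})$. Lemma \ref{lemma:projection}(b) applies to $z$ and each $z_i$. With $v=U_zm$ it gives
\[
\norm{U_zm-U_{z_i}m}_{z_i}\leq2\norm{\Pi_{z_i}v-\Pi_zv}_{z_i}\lesssim\eps_0\abs{y_1-y_2}\,\norm m_z.
\]
Hence
\[
\abs{TU_{z_1}m(y)-TU_{z_2}m(y)}\lesssim\eps_0\abs{y_1-y_2}\,\norm m_z\,(\cN(y,z_1)+\cN(y,z_2)).
\]
Thus $\Psi(y_1)=TU_{z(y_1)}m$ is a Lipschitz function of $y_1$, with values in the Hilbert space of $L^2$ solutions of the second equation in a ball about $y_0$. It is differentiable almost everywhere, simultaneously for a countable basis of polynomials $m$. By upper semicontinuity, $\abs{(\partial_j\Psi(y))(y)}\lesssim\eps_0\cN(y)\norm m_{z(y)}$. Finally, $c(y)m=\Psi(y)(y)$, and the product rule gives
\[
\textstyle\cD_y(c(y)m)=-iV_2\,c(y)m+\sum_j\gamma_j(\partial_j\Psi(y))(y).\qedhere
\]
\end{proof}

Let $\cH_k$ be the space of homogeneous harmonic polynomials of degree $k$, with the Fischer norm $\abs h^2=\bar h(\partial)h$. Put $a_j=\partial_j:\cH_k\to\cH_{k-1}$. Its adjoint is
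\[
a_j^*h=x_jh-\frac{\abs x^2\partial_jh}{2k+n-2},\qquad h\in\cH_k.
\]
The $a_j$ commute, and $\sum a_j^2=0$. A direct computation shows that on $\cH_k$
\begin{equation}\label{commutator}
\textstyle\sum_ja_j^*a_j=k,\qquad a_ia_j^*=\delta_{ij}+a_j^*a_i-\theta_ka_i^*a_j,\qquad\theta_k=\dfrac2{2k+n-2}.
\end{equation}
In particular $\sum a_ja_j^*\geq k$ and $\norm{a_j^*}^2\leq k+1$ on $\cH_k$.

We consider sequences $v=(v_k)_{k\geq1}$ of functions on $O$, where $v_k$ has values in $\cH_k\otimes\C^{N\times N}$, and we put $v_0=0$. Define
\begin{gather*}
\varphi_k=(k-1)\psi+\omega,\qquad B^k=\nabla-\nabla\varphi_k,\qquad L_k=B^k\cdot B^k,\\
X_k=a^*\cdot B^k,\qquad\epsilon_k=\frac r{\sqrt{2k+n+2s}},\qquad E_k(v)=2X_kv_k+\epsilon_kL_{k+1}v_{k+1}.
\end{gather*}
By \eqref{profilebounds}, for $k\geq1$ and $j=1,2,3$,
\begin{equation}\label{symbols}
\nabla^2\varphi_k\geq kI,\qquad\abs{\nabla^j\varphi_k}\lesssim k\Lambda^j,\qquad\abs{\nabla^j\epsilon_k}\lesssim\epsilon_k\Lambda^j,\qquad\sqrt k\,\epsilon_{k-1}\leq r.
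\end{equation}

\begin{lemma}\label{lemma:second}
If $C_0$ is large, depending only on $n$ and $N$, then every finite sequence of compactly supported functions $v_k\in H^2(O)$ satisfies
\[
\sum_{k\geq1}\norm{v_k}^2\lesssim\sum_{k\geq0}(k+1)^{-2}\norm{E_k(v)}^2.
\]
\end{lemma}
\begin{proof}
Put $Y_k=\sum a_j(B_j^k)^*$ and
\[
J_k=\norm{X_kv_k}^2-\norm{Y_kv_k}^2,\qquad e_k=\abs{\nabla v_k}^2+k^2\Lambda^2\abs{v_k}^2.
\]

\emph{Step 1: the positive term.} We show that for $k\geq1$
\begin{equation}\label{positive}
\int\Lambda^{-2}e_k\,dy\lesssim J_k.
\end{equation}
Let $\xi_j=(B_j^k)^*v_k$. We have $[(B_i^k)^*,B_j^k]=2\partial_i\partial_j\varphi_k$. Integration by parts and \eqref{commutator} give
\begin{gather*}
J_k=\int Q(\xi)\,dy+2\sum_{i,j}\big((\partial_i\partial_j\varphi_k)a_j^*v_k\,\big|\,a_i^*v_k\big),\\
Q(\xi)=\abs\xi^2-\theta_k\sum_{i,j}\langle a_j\xi_i,a_i\xi_j\rangle.
\end{gather*}
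Since $\sum_{i,j}\abs{a_j\xi_i}^2=k\abs\xi^2$ and $k\theta_k<1$, we have $0\leq Q(\xi)\leq2\abs\xi^2$. Therefore
\begin{equation}\label{Jlower}
J_k\geq\int Q(\xi)\,dy+2k^2\norm{v_k}^2.
\end{equation}

For a real unit vector $\zeta$, let $\nu_k$ be the squared norm of $\zeta\cdot a$ on $\cH_k$. By \eqref{commutator}, $\nu_1=1$ and $\nu_{k+1}=1+(1-\theta_k)\nu_k$. Hence
\[
\nu_k=\frac{k(k+n-3)}{2k+n-4},\qquad\theta_k\nu_k\leq\frac23.
\]
It follows that $Q(\zeta\otimes h)\geq\abs h^2/3$. By Plancherel's theorem, $\int Q(\nabla w)\geq\norm{\nabla w}^2/3$ for compactly supported $w$. Apply this to $w=v_k/\Lambda$, for which $\nabla w=-\xi/\Lambda+O(k\abs{v_k})$. Since $Q$ is a nonnegative form and $\Lambda\geq1$, \eqref{positive} follows from \eqref{Jlower}.

\emph{Step 2: comparison with an adjoint system.} Let $\alpha_k=1/(k+1)$ and
\[
E_k'=2\frac{\alpha_{k+1}}{\alpha_k}Y_{k+1}v_{k+1}+\frac{\alpha_k}{\alpha_{k+1}}\epsilon_kL_k^*v_k.
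\]
We expand $\sum\alpha_k^2(\norm{E_k}^2-\norm{E_k'}^2)$. The squares containing $X$ and $Y$ sum to $4\sum\alpha_k^2J_k$. For those containing $L$, use $\alpha_k^2\leq\alpha_{k-1}\alpha_{k+1}$ and $\epsilon_k\leq\epsilon_{k-1}$. We obtain
\begin{equation}\label{expand}
\sum_{k\geq0}\alpha_k^2\norm{E_k}^2\geq\sum_{k\geq1}\big(4\alpha_k^2J_k+\alpha_{k-1}^2I_k+4\alpha_k^2I_k'\big),
\end{equation}
where
\begin{align*}
I_k&=\norm{\epsilon_{k-1}L_kv_k}^2-\norm{\epsilon_{k-1}L_k^*v_k}^2,\\
I_k'&=\re\sum_j\big(a_j^*(L_{k+1}^*\epsilon_kB_j^k-B_j^{k+1}\epsilon_kL_k^*)v_k\,\big|\,v_{k+1}\big).
\end{align*}

\emph{Step 3: the errors.} With $\epsilon=\epsilon_{k-1}$ and $\varphi=\varphi_k$,
\[
I_k=-4\re\big(\epsilon^2(\Delta+\abs{\nabla\varphi}^2)v_k\,\big|\,(2\nabla\varphi\cdot\nabla+\Delta\varphi)v_k\big).
\]
Use the identities
\begin{align*}
2\re(\Delta v\,\partial_j\bar v)&=2\re\nabla\cdot(\nabla v\,\partial_j\bar v)-\partial_j\abs{\nabla v}^2,\\
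2\re(v\,\partial_j\bar v)&=\partial_j\abs v^2,
\end{align*}
and integrate by parts once. By \eqref{symbols},
\[
\abs{I_k}\lesssim\int k\epsilon^2\Lambda^2e_k\,dy\leq\int r^2\Lambda^2e_k\,dy.
\]

The two operators compared in $I_k'$ are products of $\epsilon_k$ and three factors $\pm\partial_i-\partial_i\varphi$, with $\varphi=\varphi_k$ or $\varphi_{k+1}$. They differ only in the order of the factors and by interchanges of $\varphi_k$ and $\varphi_{k+1}=\varphi_k+\psi$. Each commutation or interchange replaces a factor, counted as having size $\abs\nabla+k\Lambda$, by a coefficient of size $\Lambda$. By \eqref{symbols}, the difference is therefore $\sum_{\abs\beta\leq2}q_\beta\partial^\beta$ with
\[
\abs{q_\beta}\lesssim\epsilon_k\Lambda(k\Lambda)^{2-\abs\beta},\qquad
\abs{\nabla q_\beta}\lesssim\epsilon_k\Lambda^2\quad\text{for }\abs\beta=2.
\]
Integrate the second order terms by parts once. Since $\norm{a_j^*}\lesssim\sqrt k$,
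\[
\abs{I_k'}\lesssim\int r\Lambda(e_k+e_{k+1})\,dy.
\]

Now $r\Lambda\leq27C_0^{-3}\Lambda^{-2}$ by \eqref{profilebounds}. By \eqref{positive}, the errors in \eqref{expand} are bounded by a constant times $C_0^{-3}\sum\alpha_k^2J_k$. They are absorbed if $C_0$ is large, and \eqref{Jlower} completes the proof.
\end{proof}

We next pass to a first order system. Let $\beta_1=1$ and $\beta_{k+1}^2=(2k+n+2s)\beta_k^2$, so that $\beta_ke^{\varphi_k}=\epsilon_k\beta_{k+1}e^{\varphi_{k+1}}$. The matrices $\gamma_j$ act on $\cH_k\otimes\C^{N\times N}$ by left multiplication in the second factor.

\begin{lemma}\label{lemma:first}
Let $b_k\in H^1(O;\cH_k\otimes\C^{N\times N})$ be supported in $\overline B(0,1/10)$, with $b_0=0$. Put
\[
f_k=\cD b_k+(\gamma\cdot a^*)b_{k-1},\qquad v_k=\beta_ke^{\varphi_k}b_k,\qquad F_k=\beta_ke^{\varphi_k}f_k.
\]
If $\sum k^{-1}\norm{v_k}^2<\infty$, then
\[
\sum_{k\geq1}k^{-1}\norm{v_k}^2\lesssim\sum_{k\geq1}k^{-1}\norm{F_k}^2.
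\]
\end{lemma}
\begin{proof}
We first reduce to finite sequences. Multiply $b_k$ by $\zeta(k/K)$, where $\zeta$ is smooth, equal to $1$ on $[0,1]$ and equal to $0$ on $[2,\infty)$. The commutator contributes $O(K^{-1})\epsilon_k^{-1}(\gamma\cdot a^*)v_k$ to $F_{k+1}$, and only when $K-1\leq k\leq2K$. For fixed $s$ and $\ell$ this is $O(\abs{v_k})$. Its contribution to the right side thus tends to zero as $K\to\infty$.

Apply the first order system twice, using $\sum(a_j^*)^2=0$. This gives
\[
\Delta b_{k+1}+2a^*\cdot\nabla b_k=\cD f_{k+1}+(\gamma\cdot a^*)f_k,
\]
or, with $F_0=0$,
\begin{equation}\label{squared}
E_k(v)=\epsilon_k(\gamma\cdot B^{k+1})F_{k+1}+(\gamma\cdot a^*)F_k.
\end{equation}
We remove the derivative of $F_{k+1}$ by a correction. Let $\mu_k=\sqrt k/\epsilon_{k-1}$, and let $w_k\in H^1_0(O)$ solve $(\Delta-\mu_k^2)w_k=\cD F_k$. The energy estimate and \eqref{symbols} give
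\[
\norm{\nabla w_k}+\norm{\mu_kw_k}\lesssim\norm{F_k},\qquad k^2+\abs{\nabla\varphi_k}^2+\abs{\Delta\varphi_k}\lesssim\mu_k^2.
\]
Fix $\chi_0\in C_c^\infty(O)$ equal to $1$ on $B(0,1/9)$, and put $\tilde v_k=v_k-\chi_0w_k$. In $E_k(\tilde v)$ the term $\epsilon_k\cD F_{k+1}$ from \eqref{squared} cancels. Hence $\Delta\tilde v_k\in L^2$, so that $\tilde v_k\in H^2$. Since $\epsilon_k\mu_{k+1}=\sqrt{k+1}$, the remaining terms give
\[
\norm{E_k(\tilde v)}\lesssim\sqrt{k+1}\,(\norm{F_k}+\norm{F_{k+1}}).
\]
Apply Lemma \ref{lemma:second} to $\tilde v$, and use $\norm{w_k}\lesssim\norm{F_k}/k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
The mean of $\abs h^2$ over the unit sphere, for $h\in\cH_k$, equals the squared Fischer norm divided by $n(n+2)\cdots(n+2k-2)$; see \cite[Chapter 5]{ABR}. Evaluating a beta integral, we find for $m\in\cM_{k-1}$ that
\[
\norm{m(\,\cdot-y)}_{z(y)}^2=r^{2k-2}\beta_k^{-2}\abs m^2.
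\]
Moreover, the Fischer adjoint of $\cD$ is multiplication by $\gamma\cdot x$. Hence $(2k+n-2)^{-1/2}\cD$ is a partial isometry of $\cH_k\otimes\C^N$ onto $\cM_{k-1}$.

Let $b_k(y)$ represent, through the bilinear Fischer pairing, the linear map
\[
\cH_k\otimes\C^N\ni h\mapsto\chi(y)\,c(y)\big[(\cD h)(\,\cdot-y)\big].
\]
Then $b_0=0$, and in the notation of Lemma \ref{lemma:first},
\begin{equation}\label{normidentity}
\sum_{k\geq1}\frac{\abs{v_k(y)}^2}{2k+n-2}=e^{2\omega(y)}\chi(y)^2\norm{c(y)}^2.
\end{equation}
By Lemma \ref{lemma:equation}, $b_k\in H^1$ and the right side of \eqref{normidentity} is integrable.

When $b_k$ is differentiated in $y$, the derivative of $(\cD h)(\,\cdot-y)$ contributes $-(\gamma\cdot a^*)b_{k-1}$. So $f_k=\cD b_k+(\gamma\cdot a^*)b_{k-1}$ represents, in the same way as above, the functional $m\mapsto\cD_y(\chi(y)c(y)m)$, where $m$ is held fixed during differentiation. By Lemma \ref{lemma:equation} and the analogue of \eqref{normidentity} for this functional,
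\[
\sum_{k\geq1}k^{-1}\abs{F_k(y)}^2\lesssim(\eps_0^2\chi^2+\abs{\nabla\chi}^2)\norm{c(y)}^2.
\]
Lemma \ref{lemma:first} now gives
\[
\int\chi^2\cN^2\,dy\lesssim\eps_0^2\int\chi^2\cN^2\,dy+\int\abs{\nabla\chi}^2\cN^2\,dy.
\]
The first term on the right is finite, and it is absorbed when $\eps_0$ is small. This proves Proposition \ref{prop:key}, and with it Theorems \ref{thm:boundary} and \ref{thm:interior}.
\end{proof}

\end{document}
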